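\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bF}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\frK}{\mathfrak K}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\hL}{\widehat L}
\newcommand{\subo}{_{\bar 0}}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\inder}{inder}
\renewcommand{\labelenumi}{(\roman{enumi})}

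\begin{document}

\title[Locally finite varieties of prime exponent]{Locally finite varieties of groups of prime exponent without a finite basis}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 20E10; Secondary 17B01, 17B50, 20F50}

\keywords{Variety, finite basis, prime exponent, Engel Lie algebra, semisimplification}

\begin{abstract}
For every prime $p\geq 5$, an infinite independent system of laws is constructed in the variety of locally finite groups of exponent $p$. Hence this variety has continuum many subvarieties, and not all of them are finitely based. The same is proved for $(p-1)$-Engel Lie algebras over any field of characteristic $p$. The examples are obtained from $2\times 2$ matrices of differential forms by discarding Jordan blocks of a nilpotent derivation, a device which in characteristic $3$ turns Lie algebras into Lie superalgebras.
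\end{abstract}

\maketitle

\section{Introduction}

A variety of groups, or of Lie algebras, is \emph{finitely based} if it can be defined by finitely many identities. By Kostrikin's solution of the restricted Burnside problem for prime exponent \cite{Kos}, the locally finite groups satisfying $x^p=1$ form a variety $\frK_p$. This paper deals with the finite basis problem for the subvarieties of $\frK_p$, and with its counterpart for Lie algebras of characteristic $p$ satisfying the Engel identity $(\ad x)^{p-1}=0$.

Varieties of groups without a finite basis were found in 1970 by Ol'shanskii \cite{Ols}, Adian \cite{Adi} and Vaughan-Lee \cite{VLg}. Locally finite examples are known in exponent $8$ \cite{Bry,Kle} and, by work of Gupta and Krasilnikov, in exponent $p^2$ for odd $p$. (See the surveys \cite{GK,DreS}, and \cite{Lim} for a recent refinement in exponent $p^2$. Exponent $4$ is the subject of \cite{Four}.) For sufficiently large primes, Kozhevnikov \cite{Koz} obtained examples of exponent $p$. He used the geometric methods that produce infinite finitely generated periodic groups, and these reach neither locally finite groups nor small primes. For Lie algebras of positive characteristic there are solvable examples, due to Vaughan-Lee \cite{VLl} and Drensky \cite{Dre74,Dre23}.

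No solvable example can exist in our situation. Solvable $(p-1)$-Engel Lie algebras of characteristic $p$ are nilpotent \cite{Hig}, hence so are solvable groups of exponent $p$, and nilpotent varieties are finitely based \cite{Lyn}. Even the nonsolvability of $\frK_p$ for $p\geq 5$ is a substantial theorem of Razmyslov \cite{Raz}. To our knowledge, it has remained open for every $p\geq 5$ whether all the subvarieties of $\frK_p$ are finitely based, and likewise for $(p-1)$-Engel Lie algebras.

Both questions will be answered here in the negative. \emph{For every prime $p\geq 5$ there are continuum many locally finite varieties of groups of exponent $p$, and continuum many varieties of $(p-1)$-Engel Lie algebras over any field of characteristic $p$} (Theorem \ref{th:main}). Varieties without a finite basis will be exhibited in both cases. This settles the problem for groups of prime exponent, since groups of exponent $2$ or $3$ are nilpotent.

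The method comes from a different subject. Elduque \cite{Eld} observed that, in characteristic $3$, a Lie algebra
\begin{equation}\label{eq:Eld}
\bigl(\frsl_2(k)\oplus\inder(T)\bigr)\oplus\bigl(k^2\otimes T\bigr)
\end{equation}
attached to a symplectic triple system $T$ gives a Lie superalgebra $\inder(T)\oplus T$ when $\frsl_2(k)$ and $k^2$ are deleted. This is now understood as a case of semisimplification \cite{Kan,EO}. A nilpotent element $e\in\frsl_2(k)$ acts as a derivation, its Jordan blocks of size $p$ are discarded, and the multiplicity spaces of the other blocks inherit a product. For $p\geq 5$ the module $\frsl_2(k)$ survives this process. What disappears is its symmetric power
\begin{equation}\label{eq:Sym}
S^{p-2}\bigl(\frsl_2(k)\bigr),
\end{equation}
which for $p=3$ is the summand $\frsl_2(k)$ of \eqref{eq:Eld}. One obtains in this way an algebra of ``traceless $2\times2$ matrices'' in which any expression of degree $p-2$ in one element vanishes. This gives Engel Lie algebras of the kind discovered by Razmyslov, and no novelty is claimed for them.

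The new step is to take differential forms as entries. It turns out that the exterior differential and a central extension can both be adjoined at the cost of a single unit in the Engel degree, from $p-2$ to $p-1$. The center then contains products of de Rham classes $\omega(a)$ of degree $p$ in $a$, and such products will be shown to be the values of certain words. The classes $\omega(a)$ play the role of the elements $x^{p-1}[x,y]y^{p-1}$ in the counterexamples to Specht's problem for associative algebras \cite{Bel,Gri,Shc}, which suggested this part of the construction.

\smallskip

\emph{In what follows, $k$ is a field of characteristic $p\geq 5$, and $k=\bF_p$ whenever groups are considered.}

\smallskip

Section \ref{se:blocks} introduces the algebra of matrices and the forms $\omega(a)$. A $(p-1)$-Engel Lie algebra $\hL$ will be built from it in Section \ref{se:Lie}, and a locally finite group $\Gamma$ of exponent $p$ in Section \ref{se:group}. Finally, Section \ref{se:laws} gives the independent identities, by one argument which is valid for both $\hL$ and $\Gamma$.

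\section{Discarding Jordan blocks}\label{se:blocks}

An \emph{$e$-module} is a vector space with an operator $e$ such that $e^p=0$. On tensor products and symmetric powers, $e$ acts as a derivation. The Jordan block of size $n$ will be denoted by $J_n$, and a direct sum of copies of $J_p$ will be called \emph{free}. Free modules are injective and satisfy $\ker e\subseteq\im e$. Their direct summands, and their tensor products with arbitrary $e$-modules, are free too.

\begin{definition}
For an $e$-module $W$, put $W^\natural=\ker e/(\ker e\cap\im e)$.
\end{definition}

This is the multiplicity space of $J_1$ in $W$. Linear maps commuting with $e$ induce maps between these spaces. If $W$ is an algebra and $e$ is a derivation, then $\ker e\cap \im e$ is an ideal of the subalgebra $\ker e$, so $W^\natural$ is an algebra.

The next result is known \cite{AF}. Its short proof is included for completeness.

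\begin{lemma}\label{le:free}
The $e$-module $S^{p-2}(J_3)$ is free.
\end{lemma}
\begin{proof}
Let us show, by descending induction on $m\leq p$, that $S^n(J_m)$ is free if $0<n<p$ and $n+m>p$. For $m=p$ it is a summand of $J_p^{\otimes n}$. Multiplication by a generator of the kernel of $e$ in $J_m$ gives an exact sequence
\[
0\rightarrow S^{n-1}(J_m)\rightarrow S^n(J_m)\rightarrow S^n(J_{m-1})\rightarrow 0 .
\]
If $n+(m-1)>p$, then $n\geq 2$ and the first two terms are free. The sequence splits, so the third term is free.
\end{proof}

Let $V=\frsl_2(k)$ and let $e$ act on $\Mat_2(k)=k1\oplus V$ as $\ad E_{12}$. Then $V\cong V^*\cong J_3$. For $i\geq 1$, let
\[
\Omega_i=k[\xi_i,\eta_i,\zeta_i]\otimes\Lambda(d\xi_i,d\eta_i,d\zeta_i)
\]
be a copy of the algebra of polynomial differential forms on $V$, with the induced action of $e$. The generic matrix
\[
\ba_i=\begin{pmatrix}\xi_i&\eta_i\\ \zeta_i&-\xi_i\end{pmatrix}\in V\otimes\Omega_i
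\]
is annihilated by $e$. Take odd variables $\tau_1,\tau_2,\dots$, denote their linear span by $T$, and form the supercommutative superalgebra
\[
P=\Lambda(T)\otimes\Omega_1\otimes\Omega_2\otimes\cdots .
\]
It carries the odd derivation $d$, with $d^2=0$, and the even derivation $e$. They commute, and both annihilate $T$.

\begin{definition}
Put $\cM=(\Mat_2(k)\otimes P)^\natural$, $\cR=P^\natural$ and $\cV=(V\otimes P)^\natural$.
\end{definition}

Thus $\cM=\cR\oplus\cV$ is an associative superalgebra, $\cR$ is supercentral, and $\cM$ inherits the derivation $d$ and the trace $\tr:\cM\rightarrow\cR$. It is graded by the degree in the $\tau_j$'s, which will be called the \emph{$\tau$-degree}. Write $\langle u,v\rangle=\frac12\tr(uv)$. This form is supersymmetric.

The elements of the even part $\cV\subo$ are represented by traceless matrices over a commutative ring. Therefore $a^2=\langle a,a\rangle$ and
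\begin{subequations}
\begin{align}
[a,[b,c]]&=4\langle a,b\rangle c-4\langle a,c\rangle b,\label{eq:double}\\
8\langle a,b\rangle[c,c']&=[[a,[b,c]],c']+[c,[a,[b,c']]]+[b,[a,[c,c']]],\label{eq:scalar}
\end{align}
\end{subequations}
for any $a,b,c,c'\in\cV\subo$. (The second identity follows by expanding its right hand side with the first.)

For a commutative $k$-algebra $B$, replacing $P$ by $P\otimes B$ replaces $\cM$ by $\cM\otimes B$ and $T$ by $T\otimes B$. The arguments below are not affected by this extension of scalars. It will be used with polynomial rings and with dual numbers.

Given $a\in\cV\subo$, let $I_j(a)$ be the span of the expressions formed by products and traces, from $a$ and arbitrary elements of $\cM$, in which $a$ occurs at least $j$ times. These are ideals closed under the trace, and
\[
I_i(a)I_j(a)\subseteq I_{i+j}(a),\qquad dI_{j+1}(a)\subseteq I_j(a).
\]
Everything in the sequel rests on the following fact.

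\begin{proposition}\label{pr:rule}
$I_{p-2}(a)=0$ for any $a\in\cV\subo$.
\end{proposition}
\begin{proof}
Consider one of the spanning expressions, and choose representatives in $\ker e$ of all the elements involved. The power $a^{\otimes(p-2)}\in V^{\otimes(p-2)}\otimes P\subo$ is annihilated by $e$, and it is a symmetric tensor. As $p-2<p$, the symmetric tensors form a submodule isomorphic to $S^{p-2}(V)\otimes P\subo$, which is free by Lemma \ref{le:free}. Hence $a^{\otimes(p-2)}\in\im e$.

Inserting the $p-2$ tensor factors in the places of $p-2$ occurrences of $a$ defines a linear map $V^{\otimes(p-2)}\otimes P\subo\rightarrow\Mat_2(k)\otimes P$ which commutes with $e$. Our expression is the image of $a^{\otimes(p-2)}$, so it lies in $\im e$.
\end{proof}

Since $p-3$ is even, the following elements lie in $\cR$ for any $a\in\cV\subo$:
\[
\kappa(a)=\tfrac16\,a^{p-3},\qquad \omega(a)=\kappa(a)\tr\bigl((da)^3\bigr).
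\]

\begin{corollary}\label{co:kappa}
For any $a,c\in\cV\subo$, $\kappa(a)I_1(a)=0$ and $(\ad a)^{p-3}c=\kappa(a)c$.
\end{corollary}
\begin{proof}
The first assertion is clear. Put $q=a^2$ and $r=\frac{p-3}2$. By \eqref{eq:double},
\[
(\ad a)^{2r}c=4^rq^{r-1}\bigl(qc-\langle a,c\rangle a\bigr).
\]
The coefficient of $t$ in $(a+tc)^{p-2}=0$ gives $q^rc+2rq^{r-1}\langle a,c\rangle a=0$. In $k$ one has $2r=-3$ and $4^r=\frac14$, so $(\ad a)^{2r}c=\frac14\cdot\frac23\,q^rc$.
\end{proof}

The space $Z=\cR/d\cR$ is graded by the $\tau$-degree: $Z=\bigoplus_{N\geq0}Z_N$. The class of $u\in\cR$ will be denoted by $\overline u$.

\begin{proposition}\label{pr:omega}
For any $\sigma_1,\dots,\sigma_N\in T$ and $a_1,\dots,a_s\in\cV\subo$, the class of
\[
\sigma_1\cdots\sigma_N\,\omega(a_1)\cdots\omega(a_s)
\]
lies in $Z_N$. It is not zero if $\sigma_j=\tau_j$ and $a_i=\ba_i$ for all $i,j$.
\end{proposition}
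\begin{proof}
Keep $r=\frac{p-3}2$. If $a$ is represented by $\bigl(\begin{smallmatrix}\xi&\eta\\ \zeta&-\xi\end{smallmatrix}\bigr)$, then $\omega(a)$ is represented by $(\xi^2+\eta\zeta)^r\,d\xi\,d\eta\,d\zeta$, so $d\omega(a)=0$. If $c\in\cV\subo$ is a multiple of some $\tau_j$, then the terms of degree $\geq2$ in $c$ and $dc$ vanish, and Cartan's formula for the variation of a closed form gives
\[
\omega(a+c)-\omega(a)=d\Bigl(3\kappa(a)\tr\bigl(c\,(da)^2\bigr)\Bigr).
\]
Removing the $\tau_j$'s one at a time, we see that $\omega(a)$ is congruent modulo $d\cR$ to $\omega(a^\circ)$, where $a^\circ$ is the component of $a$ of $\tau$-degree $0$. As all the factors in our product are closed, the first assertion follows.

For the second, consider the Laplacian $\Delta=\partial_\xi^2+4\partial_\eta\partial_\zeta$ of the form $q=\xi^2+\eta\zeta$. It commutes with $e$, and $\Delta q^j=2j(2j+1)q^{j-1}$. Thus $\Delta^rq^r=(p-2)!\neq0$. Define a linear form $\lambda_i$ on $\Omega_i$ by
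\[
\lambda_i(h\,d\xi_i\,d\eta_i\,d\zeta_i)=\Delta^rh
\]
for $h$ homogeneous of degree $p-3$, and by $0$ on the other bihomogeneous components. Then $\lambda_ie=0$. Let $\lambda$ be the linear form on $P$ which takes the coefficient of $\tau_1\cdots\tau_N$, applies $\lambda_i$ to $\Omega_i$ for $i\leq s$, and takes constant terms in the other factors. It satisfies $\lambda e=0$, so it is defined on $\cR$, and it does not vanish on $\tau_1\cdots\tau_N\,\omega(\ba_1)\cdots\omega(\ba_s)$.

It remains to check that $\lambda(du)=0$ whenever $eu=0$. We may assume that $u$ is homogeneous for the polynomial degree and the form degree in each $\Omega_i$. Then $\lambda(du)=0$ unless one of these polynomial degrees is $p-2$. In that case $u$ lies in a submodule having $S^{p-2}(V^*)$ as a tensor factor. This submodule is free, so $u\in\im e$, $du\in\im e$, and $\lambda(du)=0$.
\end{proof}

\section{An Engel Lie algebra}\label{se:Lie}

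Let $\cV\subo$ act on $\cM$ by left multiplication. For $\tau,\sigma\in T$, the operator $\tau d$ is an even derivation of $\cM$, $(\tau d)(\sigma d)=0$, and $[\tau d,a]=\tau\,da$ for any $a\in\cV\subo$. Hence
\[
L=\cV\subo\oplus Td
\]
is a Lie algebra of operators on $\cM$. It will be extended by means of a variant of the usual cocycle of a current algebra \cite{Kas}.

\begin{proposition}
The space $\hL=L\oplus Z$ is a Lie algebra, with $Z$ central and
\begin{equation}\label{eq:bracket}
[a+\tau d,\,b+\sigma d]=[a,b]+\tau\,db-\sigma\,da+\overline{\langle da,b\rangle}
\end{equation}
for any $a,b\in\cV\subo$ and $\tau,\sigma\in T$.
\end{proposition}
\begin{proof}
For any $a,b,c\in\cV\subo$,
\begin{gather*}
\langle da,b\rangle+\langle db,a\rangle=d\langle a,b\rangle,\\
\langle d[a,b],c\rangle+\langle d[b,c],a\rangle+\langle d[c,a],b\rangle=2\,d\langle[a,b],c\rangle,\\
\langle d(\tau\,da),b\rangle+\langle da,\tau\,db\rangle=d\bigl(\tau\langle a,db\rangle\bigr).
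\end{gather*}
The first two equations show that $\cV\subo\oplus Z$ is a Lie algebra. The third shows that the commuting operators $\tau d$, extended by $0$ on $Z$, are derivations of it.
\end{proof}

\begin{lemma}\label{le:count}
Consider a Lie monomial in $\hL$ with entries in $\cV\subo\cup Td$, and let $s$ be the number of entries in $Td$. The monomial vanishes if either:
\begin{enumerate}
\item some $\tau d$ occurs twice; or
\item some $a\in\cV\subo$ occurs at least $p-1+s$ times.
\end{enumerate}
\end{lemma}
\begin{proof}
Expand by \eqref{eq:bracket} and the Leibniz rule. Each term of the component in $\cV\subo$ is the product of the $s$ elements of $T$ involved and of the entries from $\cV\subo$, at most $s$ of the latter being replaced by their differentials. The component in $Z$ is a sum of classes of traces of such products, with at most $s+1$ differentials. In case (i) all the terms vanish because $\tau^2=0$. In case (ii) the products lie in $I_{p-2}(a)=0$.
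\end{proof}

\begin{theorem}\label{th:Engel}
The Lie algebra $\hL$ satisfies the identity $(\ad x)^{p-1}=0$.
\end{theorem}
\begin{proof}
Take first $a\in\cV\subo$. Lemma \ref{le:count} gives $(\ad a)^{p-1}\cV\subo=0$. For $\tau\in T$, we have $(\ad a)^{p-1}(\tau d)=-(\ad a)^{p-2}(\tau\,da)$. Its component in $\cV\subo$ is $0$ by Proposition \ref{pr:rule}. By Corollary \ref{co:kappa}, its component in $Z$ is the class of
\[
-\langle da,\kappa(a)\tau\,da\rangle=\kappa(a)\tau\langle da,da\rangle ,
\]
and this is $0$ because $da$ is odd. Thus $(\ad a)^{p-1}=0$ on $\hL$.

Consider now the multilinear Lie polynomial
\[
J(x_1,\dots,x_p)=\sum_{\pi\in S_{p-1}}\ad x_{\pi(1)}\cdots\ad x_{\pi(p-1)}(x_p).
\]
In the free associative algebra one has $(\ad x)^{p-1}y=\sum_{i=0}^{p-1}x^iyx^{p-1-i}$, so $J=\sum_{\pi\in S_p}x_{\pi(1)}\cdots x_{\pi(p)}$ is symmetric in all its arguments.

Evaluate $J$ on elements of $\cV\subo\cup Td$. If two of them lie in $Td$, then $J$ is also alternating in these two, by Lemma \ref{le:count}(i), so the value is $0$. Otherwise we may assume that $x_1,\dots,x_{p-1}\in\cV\subo$, and the value is $0$ by linearization of $(\ad a)^{p-1}=0$. Hence $J=0$ on $\hL$, and $(\ad x)^{p-1}y=-J(x,\dots,x,y)=0$.
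\end{proof}

\section{A group of exponent $p$}\label{se:group}

In this section $k=\bF_p$ and $\eps^2=0$. The symbols $\exp$ and $\log$ stand for the usual series truncated after degree $p-1$, and $f(z)=\sum_{i=0}^{p-2}z^i/(i+1)!$. For any $a,b\in\cV\subo$ and $u\in L$:
\begin{subequations}
\begin{gather}
\exp(a)\exp(-a)=1,\qquad \log\exp(a)=a,\\
\exp(a)\,u\exp(-a)=\exp(\ad a)u,\label{eq:Ad}\\
\exp(a+\eps b)=\bigl(1+\eps f(\ad a)b\bigr)\exp(a).\label{eq:dexp}
\end{gather}
\end{subequations}
Indeed, the terms of degree $<p$ (in $a$, or in $a$ and $b$ together in the last formula) agree as they do in characteristic $0$. The remaining terms vanish by Proposition \ref{pr:rule}.

There is no bound on the nilpotency class in $\cV\subo$, but a form of Lazard's correspondence \cite{Laz} still holds for it.

\begin{proposition}\label{pr:Lazard}
The set $S=\exp(\cV\subo)$ is a locally finite group. For any Lie polynomial $F(x_1,\dots,x_s)$ over $\bF_p$ there is a group word $w$ such that
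\[
w(\exp a_1,\dots,\exp a_s)=\exp F(a_1,\dots,a_s)
\]
for all $a_1,\dots,a_s\in\cV\subo$. The same word works after any extension of scalars.
\end{proposition}
\begin{proof}
Let $\tilde f$ be the polynomial inverse of $f$ modulo $z^{p-2}$. For $a,b\in\cV\subo$, define $c(t)=\sum_{j=0}^{p-3}c_jt^j$ by the conditions $c_0=a$ and
\[
c'(t)\equiv\tilde f\bigl(\ad c(t)\bigr)b\pmod{t^{p-3}}.
\]
They determine $c_j$ recursively as a Lie polynomial in $a$ and $b$, homogeneous of degree $j$ in $b$. The congruence is an equality, because the omitted terms have degree $\geq p-2$ in $b$. Since $(\ad c(t))^{p-2}=0$ on $\cV\subo[t]$, we get $f(\ad c)c'=b$.

By \eqref{eq:dexp}, $Y(t)=\exp c(t)$ satisfies $Y'=bY$ and $Y(0)=\exp a$. The coefficient of $t^j$ in $Y$ has degree $j$ in $b$, so it vanishes for $j\geq p-2$. Therefore $Y(t)=\exp(tb)\exp(a)$. With $t=1$ this gives
\[
\exp(b)\exp(a)=\exp\Phi(b,a)
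\]
for a fixed Lie polynomial $\Phi(x,y)=x+y+\frac12[x,y]+\cdots$. Hence $S$ is a group. Lie monomials in $s$ elements of $\cV\subo$ of degree $>s(p-3)$ vanish, so finitely generated subalgebras are finite, and $S$ is locally finite.

Through $\Phi$, every group word is given by a Lie polynomial. For a group commutator of weight $n$, this polynomial is the corresponding Lie commutator plus terms of higher degree. Suppose that all the terms of $F$ have degree $\geq n$. There is then a product of commutators of weight $n$ whose polynomial $F_1$ agrees with $F$ in degree $n$. All the terms of $F_2=\Phi(-F_1,F)$ have degree $>n$, and $\exp F=\exp F_1\exp F_2$ on $\cV\subo$. Descending induction on $n$, starting above $s(p-3)$, finishes the proof.
\end{proof}

The operators $1+\tau d$ form an elementary abelian group of automorphisms of $\cM$, and this group normalizes $S$. Thus
\[
G=\{\exp(a)(1+\tau d):a\in\cV\subo,\ \tau\in T\}
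\]
is a locally finite group of operators on $\cM$, whose derived subgroup lies in $S$. It acts on $L$ by conjugation. This action will be denoted by $\Ad$.

Let $G_\eps$ be the group obtained in the same way after extending scalars to $k[\eps]$. By \eqref{eq:dexp}, its elements are the products $(1+\eps u)y$ with $u\in L$ and $y\in G$, so that $G_\eps=L\rtimes G$.

\begin{definition}
Let $\Psi$ be the group of operators $1+\psi$ on $\hL$, where $\psi:\hL\rightarrow Z$ is linear and vanishes on $[\hL,\hL]+Z$. Let $H\leq GL(\hL)$ be generated by $\Psi$ and the operators $\exp(\ad a)$ and $1+\ad(\tau d)$, for $a\in\cV\subo$ and $\tau\in T$. Define
\[
\Gamma=\hL\rtimes H,
\]
a group of affine transformations of $\hL$.
\end{definition}

The group $H$ fixes $Z$ pointwise, so the translations by elements of $Z$ are central in $\Gamma$. Also, $\Psi$ is central in $H$, and its commutators with translations lie in $Z$. Hence $C=Z\times\Psi$ is an abelian subgroup of the second center of $\Gamma$. In particular, $C$ centralizes the derived subgroup $\Gamma'$.

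\begin{lemma}\label{le:H}
The action of $H$ on $L=\hL/Z$ has image $\Ad G$ and kernel $\Psi$. Consequently, $\Gamma/C=L\rtimes\Ad G$ is a quotient of $G_\eps$.
\end{lemma}
\begin{proof}
The image is $\Ad G$ by \eqref{eq:Ad}. Each generator $\gamma$ of $H$ preserves $\cV\subo\oplus Z$, and we claim that it satisfies
\begin{equation}\label{eq:aut}
\gamma[u,v]=[\gamma u,\gamma v]\qquad\text{for any $u\in\hL$ and $v\in\cV\subo\oplus Z$.}
\end{equation}
This is clear for $\gamma\in\Psi$, and it follows from Lemma \ref{le:count}(i) for $1+\ad(\tau d)$. For $\exp(\ad a)$, the difference of the two sides is a combination of the elements $[(\ad a)^iu,(\ad a)^jv]$ with $i+j\geq p$. These vanish by Lemma \ref{le:count}(ii), with $s\leq1$.

Therefore \eqref{eq:aut} holds for all $\gamma\in H$. If $\gamma$ acts trivially on $L$, then $\psi=\gamma-1$ takes values in $Z$. By \eqref{eq:aut} it vanishes on $[\hL,\cV\subo]=[\hL,\hL]$, so $\gamma\in\Psi$.
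\end{proof}

\begin{theorem}\label{th:exponent}
The group $\Gamma$ is locally finite and has exponent $p$.
\end{theorem}
\begin{proof}
It is an iterated extension of the locally finite groups $\hL$, $\Psi$ and $\Ad G$, so it is locally finite. The $p$-th power of $(u,\gamma)\in\hL\rtimes H$ is $\bigl((\gamma-1)^{p-1}u,\gamma^p\bigr)$. Hence it is enough to prove that $(\gamma-1)^{p-1}=0$ for any $\gamma\in H$.

By Lemma \ref{le:H}, $\gamma=\exp(A)(1+D)(1+\psi)$ with $A=\ad a$, $D=\ad(\tau d)$ and $1+\psi\in\Psi$. The operator $X=\exp(A)(1+D)-1$ annihilates $Z$ and maps $\hL$ into $[\hL,\hL]$. Thus $X\psi=\psi X=\psi^2=0$, and $(\gamma-1)^{p-1}=X^{p-1}$.

By Lemma \ref{le:count}, $D^2=0$ and every monomial in $A$ and $D$ of length $\geq p+2$ is $0$. The terms of degree $<p$ of the Baker--Campbell--Hausdorff series are Lie polynomials with $p$-integral coefficients \cite{Laz}. So there is a Lie polynomial $x$ in $a$ and $\tau d$ such that
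\[
X=\bigl(\exp(\ad x)-1\bigr)+E,
\]
where $E$ is a combination of monomials in $A$ and $D$ of length $\geq p$. Then $X^{p-1}$ differs from $(\exp(\ad x)-1)^{p-1}$ by monomials of length at least $2p-2\geq p+2$, which vanish. Finally, $(\exp(\ad x)-1)^{p-1}=0$ by Theorem \ref{th:Engel}.
\end{proof}

The cocycle in \eqref{eq:bracket} can be recovered from commutators in $\Gamma$:

\begin{proposition}\label{pr:commutator}
Let $b,b'\in\cV\subo[\eps]$ satisfy $[b,b']=0$ in $\cM[\eps]$. Let $g,g'\in\Gamma'$ have the same images in $\Gamma/C$ as $\exp b$ and $\exp b'$. Then $gg'g^{-1}g'^{-1}$ is the translation by the coefficient of $\eps$ in $\overline{\langle db,b'\rangle}$.
\end{proposition}
\begin{proof}
Let $\Gamma$ act linearly on $\hL\oplus k$, extending its affine action on $\hL\times\{1\}$. Write $b=b_0+\eps b_1$ and $b'=b_0'+\eps b_1'$. Define an operator $X$ by
\[
X(u,\lambda)=\bigl([b_0,u]+\lambda b_1,\,0\bigr),
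\]
with the bracket of $\hL$, and define $X'$ similarly from $b'$. Then $\exp X\in\Gamma$ has linear part $\exp(\ad b_0)$ and translation part $f(\ad b_0)b_1$. By \eqref{eq:dexp}, $\exp X\in gC$, and likewise $\exp X'\in g'C$. Since $C$ centralizes $\Gamma'C$, we may replace $g$ and $g'$ by $\exp X$ and $\exp X'$.

As $[b,b']=0$, the elements $[b_0,b_0']$ and $z=[b_0,b_1']+[b_1,b_0']$ of $\hL$ lie in $Z$, and $z$ is the coefficient in the statement. Hence $XX'-X'X$ is the operator $\hat z:(u,\lambda)\mapsto(\lambda z,0)$. Its products with $X$ and $X'$, on either side, are $0$. So $X^i$ commutes with $X'^j$ unless $i=j=1$, and
\[
\exp X\exp X'-\exp X'\exp X=\hat z .
\]
The group commutator is therefore $1+\hat z$.
\end{proof}

\section{Independent identities}\label{se:laws}

Two cases will be treated at the same time.

\smallskip

\noindent\emph{Lie case:}\quad The variables range over $L$. The value of a variable $y$ is written as $a_y+\tau_yd$, and $N_y$ is the operator $\ad y$ on $\cV\subo$. Let $\cE$ be the set of functions given by Lie polynomials without linear terms.

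\smallskip

\noindent\emph{Group case:}\quad Here $k=\bF_p$, the spaces $\cM$, $\cR$, $\cV$ and $T$ are extended to $k[\eps]$, and the variables range over $G_\eps$. The value of $y$ is written as $\exp(a_y)(1+\tau_yd)$, and $N_y$ is the operator $\Ad y-1$ on $\cV\subo$. Let $\cE$ be the set of functions $\log v$, for words $v$ in the derived subgroup of the free group.

\smallskip

In both cases $\cE$ is a Lie algebra over $k$ of functions with values in $\cV\subo$. For groups this is due to Proposition \ref{pr:Lazard}. Both $\cE$ and $\cE'=[\cE,\cE]$ are invariant under each $N_y$. The equations below are meant for all values of the variables.

Consider the ideal $K_y=I_1(a_y)+\tau_y\cM$. It is closed under the trace, and Corollary \ref{co:kappa} gives
\begin{equation}\label{eq:K}
\kappa(a_y)K_y\subseteq\tau_y\cM .
\end{equation}

\begin{lemma}\label{le:N}
Let $y$ be a variable and let $u\in\cV\subo$.
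\begin{enumerate}
\item $N_yu\equiv[a_y,u]$ modulo $I_2(a_y)+\tau_y\cM$. In particular, $N_yu\in K_y$.
\item If $\tau_yu=0$, then $N_y^{p-3}u=\kappa(a_y)u$.
\item For any other variable $z$ there is $U_{y,z}\in\cE$ with $U_{y,z}\equiv\tau_z\,da_y$ modulo $K_y$.
\item For variables $z,z',z''$ different from $y$, the following hold modulo $\tau_y\cM$:
\begin{align*}
\kappa(a_y)\bigl\langle d(N_yU_{y,z}),U_{y,z'}\bigr\rangle&\equiv-\tau_z\tau_{z'}\,\omega(a_y),\\
\kappa(a_y)\bigl\langle[U_{y,z},U_{y,z'}],U_{y,z''}\bigr\rangle&\equiv-\tau_z\tau_{z'}\tau_{z''}\,\omega(a_y).
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a=a_y$. According to the case, $N_yu$ equals
\[
[a,u]+\tau_y\,du\qquad\text{or}\qquad\exp(\ad a)(u+\tau_y\,du)-u .
\]
This gives (i). If $\tau_yu=0$, then $\tau_y\,du=-d(\tau_yu)=0$. So on the annihilator of $\tau_y$, which is invariant under $\ad a$, the operator $N_y$ is $\ad a$ or $\exp(\ad a)-1$. As $(\ad a)^{p-2}=0$ on $\cV\subo$, (ii) follows from Corollary \ref{co:kappa}.

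For (iii) in the Lie case, take $U_{y,z}=[z,y]=[a_z,a]+\tau_z\,da-\tau_y\,da_z$.

In the group case, put $g=\exp a$ and $h=\exp a_z$. Then $z^j=h_j(1+j\tau_zd)$, with $h_j\in S$ and $h_j\equiv h^j$ modulo $\tau_z\cM$. The ideal $\tau_y\cM$ is invariant under $G_\eps$, and $y$ acts as $g$ modulo this ideal. Also $g\equiv1$ and $dg\equiv da$ modulo $I_1(a)$. Therefore, modulo $K_y$,
\[
z^jyz^{-j}y^{-1}\equiv h_j(g+j\tau_z\,dg)h_j^{-1}g^{-1}\equiv1+j\tau_z\,h^j(da)h^{-j}.
\]
Since $\tau_z^2=0$, the logarithm of this element is congruent to $j\tau_z\,h^j(da)h^{-j}$. Take
\[
U_{y,z}=-\sum_{j=1}^{p-1}j^{-1}\log\bigl(z^jyz^{-j}y^{-1}\bigr)\in\cE .
\]
By Proposition \ref{pr:rule}, conjugation by $h$ on $\cM$ satisfies $\sum_{j=0}^{p-1}(\Ad h)^j=(\Ad h-1)^{p-1}=0$. Hence $U_{y,z}\equiv\tau_z\,da$.

Finally, (i), (iii) and $dI_2(a)\subseteq I_1(a)$ give, modulo $K_y$,
\[
d(N_yU_{y,z})\equiv[da,U_{y,z}]\equiv-2\tau_z(da)^2,\qquad
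[U_{y,z},U_{y,z'}]\equiv-2\tau_z\tau_{z'}(da)^2 .
\]
Now (iv) follows from \eqref{eq:K}.
\end{proof}

The next result shows that multiplication by certain closed forms can be carried out by means of words.

\begin{proposition}\label{pr:multipliers}
\leavevmode
\begin{enumerate}
\item If $u,v\in\cE$, then $\langle u,v\rangle\cE'\subseteq\cE'$.
\item If $u\in\cE$ and $v\in\cE'$, then $\langle u,v\rangle\cE\subseteq\cE$.
\item For distinct variables $y,z,z'$, the function
\[
\mu(y,z,z')=\tau_y\tau_z\tau_{z'}\,\omega(a_y)
\]
satisfies $\mu(y,z,z')\cE'\subseteq\cE'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Item (i) is a consequence of \eqref{eq:scalar}. For $w\in\cE$, equation \eqref{eq:double} gives $4\langle u,v\rangle w=[u,[v,w]]+4\langle u,w\rangle v$, so (ii) follows from (i).

For (iii), put $u=N_yU_{y,z}$, $v=U_{y,z'}$ and $\varphi=\langle u,v\rangle$. By invariance of the trace, $\tau_y\,d\varphi$ equals
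\[
\langle N_yu,v\rangle+\langle u,N_yv\rangle\qquad\text{or}\qquad
\langle(\Ad y)u,(\Ad y)v\rangle-\langle u,v\rangle,
\]
according to the case. Hence, for any $w\in\cE'$, the function $\tau_y(d\varphi)w$ lies in $\cE'$ by (i). It is annihilated by $\tau_y$, so Lemma \ref{le:N}(ii) shows that
\[
\kappa(a_y)\tau_y(d\varphi)w=N_y^{p-3}\bigl(\tau_y(d\varphi)w\bigr)\in\cE'.
\]
In $d\varphi=\langle du,v\rangle+\langle u,dv\rangle$ the second summand lies in $K_y$. By \eqref{eq:K} and Lemma \ref{le:N}(iv), we conclude that $\kappa(a_y)\tau_y\,d\varphi=-\mu(y,z,z')$.
\end{proof}

\begin{theorem}\label{th:words}
For each $n\geq1$ there is a Lie polynomial (respectively, a group word) $w_n$ in $3n+5$ variables such that all the values of $w_n$ on $\hL$ (respectively, on $\Gamma$) lie in $Z_{3n+5}$, and some value is a nonzero element of $Z_{3n+5}$.
\end{theorem}
\begin{proof}
Take variables $y_1,\dots,y_{n+2}$, $z_1,\dots,z_{2n-2}$ and $s_1,\dots,s_5$, and abbreviate $y=y_{n+1}$ and $x=y_{n+2}$. The function
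\[
\mu=\mu(y_1,y,x)\prod_{i=2}^n\mu(y_i,z_{2i-3},z_{2i-2})
\]
satisfies $\mu\cE'\subseteq\cE'$ and $\tau_y\mu=\tau_x\mu=0$. By Lemma \ref{le:N}(ii),
\[
v=N_y^{p-3}\bigl(\mu[U_{y,s_1},U_{y,s_2}]\bigr)=\mu\,\kappa(a_y)[U_{y,s_1},U_{y,s_2}]
\]
lies in $\cE'$. Lemma \ref{le:N}(iv) gives
\[
\nu:=\langle v,U_{y,s_3}\rangle=-\mu\,\tau_{s_1}\tau_{s_2}\tau_{s_3}\,\omega(a_y).
\]
Then $\tau_x\nu=0$, and $\nu\cE\subseteq\cE$ by Proposition \ref{pr:multipliers}(ii). Thus the functions
\[
b=N_xU_{x,s_4},\qquad b'=N_x^{p-3}\bigl(\nu U_{x,s_5}\bigr)=\nu\,\kappa(a_x)U_{x,s_5}
\]
lie in $\cE$. Since $b\in K_x$ and $\nu\kappa(a_x)K_x=0$, we have $[b,b']=0$. Using Lemma \ref{le:N}(iv) once more,
\begin{equation}\label{eq:value}
\langle db,b'\rangle=-\nu\,\tau_{s_4}\tau_{s_5}\,\omega(a_x)
=\pm\Bigl(\prod_t\tau_t\Bigr)\omega(a_{y_1})\cdots\omega(a_{y_{n+2}}),
\end{equation}
where $t$ runs over all the $3n+5$ variables.

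Let $w_n$ be the commutator of two Lie polynomials (respectively, two words in the derived subgroup) that define $b$ and $b'$.

In the Lie case, \eqref{eq:bracket} shows that the value of $w_n$ on any elements of $\hL$ is the class of \eqref{eq:value}, computed on their images in $L$. By Proposition \ref{pr:omega} it lies in $Z_{3n+5}$. It is not $0$ if $a_{y_i}=\ba_i$ for all $i$ and the $\tau_t$'s are $\tau_1,\dots,\tau_{3n+5}$.

In the group case, given elements of $\Gamma$, choose elements of $G_\eps$ with the same images in $\Gamma/C$ (Lemma \ref{le:H}). By Proposition \ref{pr:commutator}, the value of $w_n$ is the coefficient of $\eps$ in the class of \eqref{eq:value}, computed on the chosen elements. By Proposition \ref{pr:omega}, over $k[\eps]$, it lies in $Z_{3n+5}$. Every tuple in $G_\eps$ arises in this way. The value is not $0$ if $a_{y_i}=\ba_i$ for all $i$ and the $\tau_t$'s are $\eps\tau_1,\tau_2,\dots,\tau_{3n+5}$.
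\end{proof}

The results announced in the Introduction now follow.

\begin{theorem}\label{th:main}
Let $p\geq5$ be a prime.
\begin{enumerate}
\item For every set $\Sigma$ of positive integers there is a locally finite group of exponent $p$ which satisfies the law $w_n=1$ if and only if $n\in\Sigma$. The variety $\frK_p$ has continuum many subvarieties, and its subvariety defined by all the laws $w_n=1$ is not finitely based.
\item Let $k$ be any field of characteristic $p$. For every $\Sigma$ there is a $(p-1)$-Engel Lie algebra over $k$ which satisfies $w_n=0$ if and only if $n\in\Sigma$. There are at least continuum many varieties of $(p-1)$-Engel Lie algebras over $k$, and the one defined by $(\ad x)^{p-1}y=0$ and all the identities $w_n=0$ is not finitely based.
\end{enumerate}
\end{theorem}
\begin{proof}
The space $Z_\Sigma=\bigoplus_{n\in\Sigma}Z_{3n+5}$ is a central subgroup of $\Gamma$ and a central ideal of $\hL$. By Theorem \ref{th:words}, $w_n$ is an identity of $\Gamma/Z_\Sigma$, or of $\hL/Z_\Sigma$, if and only if $n\in\Sigma$. These quotients lie in the required varieties by Theorems \ref{th:exponent} and \ref{th:Engel}, and different sets $\Sigma$ give different subvarieties.

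If the subvariety defined by all the $w_n$'s had a finite basis, that basis would follow from the identities of the ambient variety together with finitely many of the $w_n$'s. Taking $\Sigma$ to be the set of their indices gives a contradiction.
\end{proof}

Groups of exponent $2$ are abelian and groups of exponent $3$ are nilpotent of class at most $3$. By Lyndon's theorem \cite{Lyn}, every variety of such groups is finitely based. Therefore:

\begin{corollary}
Let $p$ be a prime. All locally finite varieties of groups of exponent $p$ are finitely based if and only if $p\leq3$.
\end{corollary}

\begin{remark}
The Engel degree $p-1$ is the one forced on the Lie ring of a group of exponent $p$. Razmyslov's nonsolvable examples \cite{Raz} already exist in degree $p-2$, and $\cV\subo$ satisfies the Engel identity of that degree. The construction above does not decide whether every variety of $(p-2)$-Engel Lie algebras of characteristic $p$ is finitely based.
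\end{remark}

\end{document}
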